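# Near-Optimal Dynamic Spanners against an Adaptive Adversary via Witness Repair

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we show that a spanner with a near-optimal trade-off between stretch and size can be maintained efficiently against an adaptive adversary.

Formally, for every $2\le k\le c\sqrt{\log n/\log\log n}$, we maintain a spanner of a fully dynamic $n$-vertex graph with stretch $O(k\log^2 k)$ and $O(n^{1+1/k})$ edges in amortized update time $O(n^{1/k})$. Stretch $\Omega(k)$ is necessary at this size even in static graphs. The best previous stretch for this size and update time was $2^{O(k^6)}$, achieved deterministically by Chuzhoy and Parter. Our algorithm is randomized, but the adversary may see every random bit drawn so far.

Our approach resembles the witness maintenance that Hua, Kyng, Probst Gutenberg and Wu developed for expander decompositions. We let the spanner itself be the witness, and we repair it in such a way that successive repairs do not lengthen its paths.

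## 1 Introduction

Spanners compress a graph while approximately preserving its distances. Since their introduction [PS89], they have become a standard tool in shortest-path algorithms, routing and sparsification. In static graphs they are well understood: stretch $2k-1$ is achievable with $O(n^{1+1/k})$ edges [ADD+93], and dense graphs of high girth show that stretch $\Omega(k)$ is needed at this size.

In dynamic graphs, essentially the same trade-off can be maintained with polylogarithmic update time, provided that the updates are fixed in advance [BKS12, FG19]. This assumption fails when the spanner is used inside another algorithm, whose next update depends on the current spanner. Without it, far less is known. In this article, we recover the static trade-off in the adaptive setting up to a factor $O(\log^2 k)$ in the stretch.

### 1.1 Spanners and Adversaries

Graphs are undirected, simple and unweighted unless stated otherwise.

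**Definition 1.1 (Spanner).** A subgraph $H\subseteq G$ is a *spanner of stretch $\alpha$* if $\mathrm{dist}_H(u,v)\le\alpha$ for every edge $uv$ of $G$.

A *fully dynamic* graph undergoes edge insertions and deletions. An *adaptive* adversary chooses each update after seeing the previous outputs. We also allow it to see all past random choices.

### 1.2 A Natural Meta-Algorithm for Dynamic Spanners

The following scheme is in the spirit of [BBG+22, CP25].

> **Algorithm 1: MetaAlgorithm**
> 1. Distribute the edges among well-connected clusters.
> 2. In each cluster, keep a sparse subgraph that spans the edges of the cluster.
> 3. After a deletion, repair this subgraph. If a vertex is too damaged, prune it and insert its edges anew.

The difficulty lies in the meaning of "well-connected". Balls around random centers give optimal stretch, but an adaptive adversary can locate a center and delete its edges. Expanders withstand such attacks, but their diameter can be logarithmic.

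**Earlier Work.** Ausiello, Franciosa and Italiano [AFI06] gave deterministic algorithms for stretch $3$ and $5$ with update time $O(n)$. Using expanders, Bernstein et al. [BBG+22] maintained $\tilde O(n)$ edges with polylogarithmic stretch and amortized update time against an adaptive adversary. Bhattacharya, Saranurak and Sukprasert [BSS22] obtained stretch $3$ with $\tilde O(n^{3/2})$ edges and update time $\tilde O(\sqrt n)$. They also obtained stretch $2k-1$ with few changes per update, but with polynomial update time.

The closest result is due to Chuzhoy and Parter [CP25], whose clusters are low-diameter routers, a relative of hop-constrained expanders [HRG22]. For $512\le k\le(\log n)^{1/49}$ and $1/k\le\delta\le1/400$, they deterministically maintain a spanner of size $n^{1+O(1/k)}$ and stretch $\mathrm{poly}(k)\cdot2^{O(1/\delta^6)}$ in worst-case update time $n^{O(\delta)}$. To our knowledge, it has been open whether the exponential dependence on $1/\delta$ can be avoided against an adaptive adversary.

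### 1.3 Our Contributions

**Theorem 1.2 (Adaptive Dynamic Spanner).** There is a constant $c>0$ such that the following holds for every integer $2\le k\le c\sqrt{\log n/\log\log n}$. Given an initially empty $n$-vertex graph undergoing polynomially many edge insertions and deletions, we can explicitly maintain a spanner with stretch $O(k\log^2k)$ and $O(n^{1+1/k})$ edges in amortized update time $O(n^{1/k})$. The guarantees hold with high probability against an adaptive adversary that sees all past random choices.

For size $n^{1+O(1/k)}$ and update time $n^{O(1/k)}$, this lowers the stretch from $2^{O(k^6)}$ to $O(k\log^2 k)$. Unlike [CP25], our algorithm is Monte Carlo and its time bound is amortized. We do not know whether the factor $\log^2k$ can be removed, and we have not optimized constants.

### 1.4 Techniques

**High-level Approach.** Our approach has parallels with the expander maintenance of Hua, Kyng, Probst Gutenberg and Wu [HKPW23]. They refine a cluster only along a sparse cut that they have actually found, and otherwise they keep a witness of its expansion. Damage to the witness is recorded in a vector $\mathbf r$ whose $\ell_1$-norm grows slowly with the updates, and the witness is repaired locally.

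Like them, we keep a witness and repair it locally, though we use none of their theorems. Their witnesses are repaired from other witnesses, so the loss in quality compounds over the levels. For us, such a loss would mean exponential stretch. Our witness differs in both what it certifies and how it is repaired.

**Flat Clusters.** Let $K=n^{1/k}$. We call a cluster *flat* if a random walk of length $O(k\log k)$ from any vertex is within a factor $K$ of uniform in squared $\ell_2$-norm. If walks do not spread this fast, we find many small sets that retain an unusually large share of their edges, and we recurse on them. Recursion on subgraphs loses edges, but it does not lengthen paths. The connection between slowly spreading walks and small non-expanding sets comes from Arora, Barak and Steurer [ABS10]. To find all the sets at once, we use bit-by-bit heavy-hitter decoding in the style of [CM05].

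**The Witness.** Each vertex samples, in advance, many *blocks* of $K^{O(1)}$ incident edges. For each of $h+1=O(k\log^2k)$ layers it keeps one block active, and the witness is the union of the active blocks. A union bound of the kind used for samplers [Zuc97] handles a single step. From it we deduce that, for *every* choice of active blocks, an $h$-step walk through them ends in almost the same distribution as the true walk. Thus the adversary gains nothing by steering our choices.

**Repairing the Witness.** A vector $\mathbf r_i$ tracks the probability that an $i$-step walk meets a deleted edge. A vertex repairs itself by moving to a block of at most average damage. Its entry in $\mathbf r_i$ rises only when all its blocks are damaged, much as a level rises in an Even–Shiloach tree [ES81]. If the walks from the two ends of an edge overlap and are nearly undamaged, they meet inside the witness. Pruned edges are inserted anew using the logarithmic method [BS80], as in [BBG+22].

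### 1.5 Applications

**Application #1: Almost-Linear Size with Sublogarithmic Stretch.** Any $k=\omega(1)$ gives size $n^{1+o(1)}$ and update time $n^{o(1)}$, so the stretch may grow arbitrarily slowly. The largest permitted $k$ gives stretch $O(\sqrt{\log n}(\log\log n)^{3/2})$ with update time $2^{O(\sqrt{\log n\log\log n})}$.

**Application #2: Weighted Graphs.** For weights in $[1,U]$, run one instance for each weight class $[2^i,2^{i+1})$. The stretch doubles, and the size grows by a factor $O(\log(2U))$.

## 2 Preliminaries

**Parameters.** Let $\ell=\lceil\log_2n\rceil$, with $n$ sufficiently large. Until the last paragraph of Section 5, we fix an integer $k\ge20$ such that $K=n^{1/k}$ satisfies
$$K^{1/k}\ge\ell^{10}.\tag{1}$$
We set
$$t=\lceil k\ln(2k)\rceil,\qquad t'=\lceil2t\log_2(2k)\rceil,\qquad h=t'+3t,\qquad \eta=\frac1{12(h+1)},$$
$$Z=\lceil100h^3K\rceil,\qquad\zeta=1/Z,\qquad\Gamma=tKZ,\qquad\Delta=\lceil CZ^5\Gamma\ell\rceil,$$
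where $C$ is a large constant. Then $h=O(k\log^2k)$. By (1) we have $k\le\sqrt\ell$, and hence $3/\eta=36(h+1)\le\ell$. All these parameters are at most $K^{O(1)}$, where the exponent never depends on $k$.

**Vectors and Arithmetic.** The norm $\|\cdot\|$ is Euclidean. We write $e_v$ for a unit vector and $\mathbf 1_A$ for an indicator vector. Inequalities between vectors are entrywise, and a scalar stands for a constant vector. We count arithmetic operations at unit cost; polylogarithmic precision suffices, and its cost is absorbed in $K^{O(1)}$. "With high probability" (w.h.p.) means with probability $1-n^{-a}$ for any desired constant $a$.

**Walks.** Let $X$ be a graph with $N\le n^2=K^{2k}$ vertices and a degree bound $D\le n^2$. Its *walk matrix* $M$ is its adjacency matrix divided by $D$. This matrix is symmetric and nonnegative with row sums at most $1$. It therefore does not increase $\|\cdot\|$, and it maps $[0,1]$-valued vectors to $[0,1]$-valued vectors.

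**Definition 2.1 (Flat Graph).** The graph $X$ is *flat* if $\|M^te_v\|^2\le K/N$ for every vertex $v$. An edge $xy$ is *supported* if $M^{2h+1}(x,y)\ge1/(8N)$.

**Claim 2.2.** If $X$ is flat, then:

1. for $s\ge 2t$, every entry of $M^s$ is at most $K/N$, and
2. for $0\le s\le t$ and every nonempty vertex set $A$, we have $\|M^s\mathbf 1_A\|^2\le|A|\,(K|A|/N)^{s/t}$.

*Proof.* For the first item, apply Cauchy–Schwarz to $\langle M^te_x,M^{s-t}e_y\rangle$. For the second, Hölder's inequality in an eigenbasis gives $\|M^sf\|^2\le\|f\|^{2(1-s/t)}\|M^tf\|^{2s/t}$. The triangle inequality gives $\|M^t\mathbf 1_A\|^2\le|A|^2K/N$. ∎

**Random Projections.** We use the following form of the Johnson–Lindenstrauss lemma.

**Fact 2.3 (see [Ach03]).** Fix $n^{O(1)}$ vectors and $\xi\in(0,1)$. Let $R$ have $q=O(\xi^{-2}\log n)$ rows and independent uniform entries $\pm1/\sqrt q$. W.h.p., all pairs $a,b$ of these vectors, including $a=b$, satisfy $|\langle Ra,Rb\rangle-\langle a,b\rangle|\le\xi\|a\|\|b\|$.

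If $X$ has $m$ edges, then all vectors $RM^se_v$ can be computed together in time $O(sq(m+N))$.

## 3 One-Shot Flattening

This section is static. Its main lemma either refines a graph into much smaller ones or certifies that a subgraph is flat.

**Lemma 3.1.** Let $X$ have $N\le n^2$ vertices, $m$ edges and degree bound $D$, where $ND\le2(1+\eta)m$. W.h.p., Algorithm 2 runs in time $mK^{O(1)}$ and outputs either

1. a number $Q>K$ and vertex-disjoint subgraphs of $X$ that have at most $mQ^{-1/3}$ edges each and at least $mQ^{-5/k}$ edges in total, or
2. a flat spanning subgraph $X'$ with degree bound $D$, together with at least $m/(4K)$ edges that are supported in $X'$.

Below, $Q_j=N^{(1-1/k)^j}$, and $M$ is always the walk matrix of the current graph $X'$.

> **Algorithm 2: SplitOrFlatten$(X,D)$**
> 1. Set $X'\gets X$ and $j\gets0$.
> 2. While $Q_j>K$:
>    - Estimate every $\|M^{j+1}e_v\|^2$ within a factor $2$. Mark $v$ if its estimate exceeds $Q_{j+1}/(2N)$.
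>    - If more than $\eta N/t$ vertices are marked, return $Q=Q_j$ and the subgraphs constructed in the proof of Case 1.
>    - Otherwise, delete from $X'$ all edges at marked vertices, and increment $j$.
> 3. Estimate $M^{2h+1}(x,y)$ within $\pm1/(16N)$ for every edge $xy$ of $X'$.
> 4. Return $X'$ and the edges whose estimate is at least $3/(16N)$.

Since $Q_t\le N^{1/(2k)}\le K$, the loop has at most $t$ iterations. Whenever its condition is evaluated,
$$\|M^je_v\|^2\le Q_j/N\quad\text{for all }v.\tag{2}$$
Indeed, (2) is trivial for $j=0$. Unmarked vertices satisfy it for $j+1$, marked vertices become isolated, and deleting edges only decreases the entries of powers of $M$.

**Proof of Case 1.** Write $Q=Q_j$ and $\rho=Q^{-1/k}$. Then $K^{-2}\le\rho\le\ell^{-10}$ and $Q_{j+1}=\rho Q$. Each marked vertex has $\|M^{j+1}e_v\|^2\ge\rho Q/(4N)$, so
$$\sum_v\|M^{j+1}e_v\|^2\ge\frac{\eta}{4t}\rho Q\ge2\rho^2Q.$$
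Let $F=(M^j+M^{j+1})/2$. It is symmetric and nonnegative. Its rows have sum at most $1$ and, by (2), squared norm at most $Q/N$. Keeping only the two cross terms in the expansion of $\langle Fe_v,MFe_v\rangle$ gives
$$\sum_{v,x,y}M(x,y)F(v,x)F(v,y)\ge\frac12\sum_v\|M^{j+1}e_v\|^2\ge\rho^2Q.$$

*Choosing a threshold.* For a triple $(v,x,y)$, let $\mu$ and $\bar\mu$ be the smaller and the larger of $F(v,x)$ and $F(v,y)$. We have $\sum M(x,y)\bar\mu^2\le2\sum_{v,x}F(v,x)^2\le2Q$. By Cauchy–Schwarz,
$$\sum_{v,x,y}M(x,y)\mu^2\ge\rho^4Q/2.$$
Put $\theta_0=\rho^4Q/(4N)$. Triples with $\mu<\theta_0$ contribute at most $\theta_0\sum M(x,y)F(v,x)\le\theta_0N=\rho^4Q/4$ to this sum.

Every other triple has $\theta\le\mu<2\theta$ for some threshold $\theta=2^i\theta_0\le\sqrt{Q/N}$. As $\theta_0\ge1/(4N)$, there are at most $3\ell$ thresholds. Hence, for one of them,
$$\#\{(v,x,y): xy\in E(X'),\ \mu\ge\theta\}\ \ge\ \frac{\rho^4QD}{48\ell\theta^2}.\tag{3}$$

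*Labeling the vertices.* Give the vertices distinct names of $2\ell$ bits. A *trial* with threshold $\theta$ makes each vertex a *seed* independently with probability $p=\theta^2N/(32\ell Q)\le1$, and gives it an independent random sign $\sigma_v$. For every bit position $i$, every $b\in\{0,1\}$ and every vertex $x$, it computes
$$g_{i,b}(x)=\sum_{\text{seeds }v\text{ whose }i\text{-th bit is }b}\sigma_vF(v,x).$$
This takes $4\ell$ multiplications of $F$ by a vector. The $i$-th bit of the *label* of $x$ is the $b$ with the larger $|g_{i,b}(x)|$, with ties broken arbitrarily. A *class* consists of all vertices with the same label.

We say that a seed $v$ *captures* $x$ if $F(v,x)\ge\theta$ and the other seeds together contribute less than $\theta/2$ in absolute value to each $g_{i,b}(x)$. In this case the label of $x$ is the name of $v$. In particular, at most one seed captures $x$.

Condition on $v$ being a seed. The squares of the contributions of the other seeds at $x$, summed over $i$ and $b$, have expectation at most $2\ell pQ/N=\theta^2/16$. By Markov's inequality, this sum is below $\theta^2/4$ with probability at least $3/4$. So for a triple counted in (3), $v$ captures both $x$ and $y$ with probability at least $p/2$. The expected number of edges whose ends are captured by a common seed is therefore at least
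$$\frac12\cdot\frac p2\cdot\frac{\rho^4QD}{48\ell\theta^2}=\frac{\rho^4ND}{6144\,\ell^2}\ge2\rho^5ND.$$

*Discarding large classes.* We discard every class with more than $N/\sqrt Q$ vertices. There are at most $\sqrt Q$ of them. A seed captures at most $1/\theta_0$ vertices, and these span at most $D/(2\theta_0)$ edges. Of the edges just counted, we thus lose at most
$$\frac{\sqrt Q\,D}{2\theta_0}=2\rho^{k/2-4}ND\le\rho^5ND.$$
The number of edges inside the remaining classes has expectation at least $\rho^5ND$ and never exceeds $ND/2$. With probability at least $\rho^5$, it is at least $\rho^5ND/2\ge mQ^{-5/k}$.

We run $O(K^{10}\ell)$ trials for every threshold and return the subgraphs induced by the remaining classes of the best trial. W.h.p., they contain enough edges. Each has at most $ND/(2\sqrt Q)\le mQ^{-1/3}$ edges.

**Proof of Case 2.** When the loop ends, $j\le t$ and $Q_j\le K$. So $X'$ is flat by (2). At most $\eta ND$ edges were deleted, which gives
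$$\mathbf 1^\top M\mathbf 1\ge\frac N{1+\eta}-2\eta N\ge(1-3\eta)N.$$
The largest eigenvalue of $M$ is thus at least $1-3\eta$, and
$$\sum_{x,y}M(x,y)M^{2h+1}(x,y)=\operatorname{tr}M^{2h+2}\ge(1-3\eta)^{2h+2}\ge\frac12.$$
Pairs with $M^{2h+1}(x,y)<1/(4N)$ contribute at most $1/4$ in total. By Claim 2.2, every other pair contributes at most $K/(ND)$. Hence at least $ND/(8K)\ge m/(4K)$ edges have $M^{2h+1}(x,y)\ge1/(4N)$. All of these edges are returned, and every returned edge is supported.

**Runtime Analysis.** The estimates in Step 2 use Fact 2.3 with $\xi=1/2$. Step 3 uses it with $\xi=1/(16K)$ on the vectors $M^he_x$ and $M^{h+1}e_y$, whose squared norms are at most $K/N$. Since $N\le4m$, the estimates and the trials take time $mK^{O(1)}$. This proves Lemma 3.1. ∎

**From One Step to a Decomposition.** A *piece* of a graph $G'$ is obtained from a subgraph of $G'$ by splitting vertices into copies. Each edge of a piece is thus a distinct edge of $G'$, and walks in the piece map to walks in $G'$. Pieces may share edges, but each edge will have only one *owner*.

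**Lemma 3.2.** Let $G'$ have $m$ edges and at most $n$ vertices. W.h.p., we can compute in time $mK^{O(1)}$ a list of pieces, each declared *sparse* or *flat*, and an owner for each edge among the pieces containing it, such that:

1. every flat piece satisfies Definition 2.1, and all edges that it owns are supported in it,
2. the edges of sparse pieces and the vertices of flat pieces number $nK^{O(1)}$ in total, and
3. each edge lies in $K^{O(1)}$ pieces, and the sum of $ND$ over all flat pieces is $mK^{O(1)}$.

*Proof.* We define a procedure $\mathrm{Refine}(J)$. Drop the isolated vertices of $J$, let $n_J$ and $m_J$ count its vertices and edges, and set $D=\lfloor2\eta m_J/n_J\rfloor$. If $D=0$, output $J$ as a sparse piece that owns all its edges. In this case $m_J\le\ell n_J$.

Otherwise, split each vertex $v$ into $\lceil\deg(v)/D\rceil$ copies of degree at most $D$. The resulting graph $X$ has $N\le2m_J\le n^2$ vertices, and
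$$ND\le2m_J+n_JD\le2(1+\eta)m_J.$$
Since $D\ge\eta m_J/n_J$, we also have $N\le3n_J/\eta\le\ell n_J$. Apply Lemma 3.1 to $X$. In Case 2, output $X'$ as a flat piece that owns the returned edges. In Case 1, recurse on each returned subgraph that has an edge.

Let $\alpha=15/k$. We claim that $\mathrm{Refine}(J)$ assigns owners to at least $m_J^{1-\alpha}/(4K)$ edges. This is clear when $J$ yields a piece directly. Otherwise it follows by induction, because the subgraphs have edge counts $m_i$ with
$$\sum_im_i^{1-\alpha}\ge m_JQ^{-5/k}\,(m_JQ^{-1/3})^{-\alpha}=m_J^{1-\alpha}.$$
As $m_J^\alpha\le K^{30}$, at least a $1/(4K^{31})$ fraction of the edges receive an owner.

Each recursive call has fewer edges than its parent by a factor of at least $K^{1/3}$, so the depth is at most $6k$. Sibling calls are vertex-disjoint. The output pieces are therefore edge-disjoint and, by (1), have at most $n\ell^{6k+1}\le nK$ vertices in total. The sum of $ND$ over the flat ones is at most $4m_J$, and the running time is $m_JK^{O(1)}$.

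We run Refine repeatedly on the edges of $G'$ that have no owner yet. After $O(K^{31}\ell)$ rounds none remain, and summing over the rounds proves the lemma. ∎

## 4 Witness Repair

We now handle deletions in a single flat graph. Throughout this section, $M$ is the walk matrix of the *initial* graph, and "supported" refers to this matrix.

**Lemma 4.1.** Let $X$ be a flat graph with vertex set $V$, $N$ vertices and degree bound $D$. As edges of $X$ are deleted, we can maintain a subgraph $W$ of the current graph with at most $(h+1)N\Delta$ edges, and a growing set $P\subseteq V$ of *pruned* vertices, such that:

1. after $d$ deletions, $|P|\le(4h+2)Zd/D$, and
2. every supported edge $xy$ with $x,y\notin P$ has $\mathrm{dist}_W(x,y)\le2h+1$.

The total time is $NDK^{O(1)}$. Randomness is used only at initialization, and w.h.p. the guarantees hold for all deletion sequences simultaneously.

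**Blocks.** Each vertex $v$ has $D$ *slots* indexed by $\mathbb Z_D$. Its edges occupy $\deg(v)$ of them, and the others are *empty*. The vertex draws independent uniform shifts $\tau_1,\dots,\tau_\Delta\in\mathbb Z_D$. For $b\in\mathbb Z_D$, its *block* $(v,b)$ is the multiset of slots $b+\tau_1,\dots,b+\tau_\Delta$.

Each block thus consists of $\Delta$ independent uniform slots. Moreover, each slot occurs exactly $\Delta$ times among the blocks of $v$.

For $f\in\mathbb R^V$, let $B_{v,b}f$ be the average, over the slots of $(v,b)$, of the value of $f$ at the other end of the slot's edge. Empty slots count as $0$. The expectation of $B_{v,b}f$ is $(Mf)(v)$. A *selection* is a matrix $S$ whose row $v$ equals $B_{v,b}$ for some $b$ depending on $v$. Selections are nonnegative and have row sums at most $1$.

**Claim 4.2.** W.h.p., the following hold for all $f\in[0,1]^V$.

1. There is a set $Y(f)$ of size at most $\|f\|^2/\Gamma$ such that $|(Sf)(v)-(Mf)(v)|\le\zeta$ for every selection $S$ and every $v\notin Y(f)$.
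2. For every selection $S$ and every $s\ge t$, we have $|SM^sf-M^{s+1}f|\le\zeta$.

*Proof.* Let $\Gamma'=27Z^3\Gamma$. Call $v$ *bad* for $A\subseteq V$ if some block of $v$ has $|B_{v,b}\mathbf 1_A-(M\mathbf 1_A)(v)|>\zeta/3$. By Hoeffding's inequality, this has probability at most $p_0=2De^{-2\Delta\zeta^2/9}$, independently for different $v$.

Fix $a\ge1$ and let $u=\lfloor a/\Gamma'\rfloor+1$. The probability that some set of size $a$ has at least $u$ bad vertices is at most
$$N^a(Np_0)^u\le(N^{\Gamma'+1}p_0)^u.$$
By the choice of $\Delta$, this is an arbitrarily small inverse polynomial in $n$. So w.h.p., every set $A$ has at most $|A|/\Gamma'$ bad vertices.

Given $f$, let $A_i=\{v:f(v)\ge i/(3Z)\}$ for $1\le i\le3Z$. Let $Y(f)$ consist of the vertices that are bad for some $A_i$. Since $|A_i|\le9Z^2\|f\|^2$, we have $|Y(f)|\le\|f\|^2/\Gamma$. The vector $f'=\frac1{3Z}\sum_i\mathbf 1_{A_i}$ satisfies $0\le f-f'\le\zeta/3$, and $|Sf'-Mf'|\le\zeta/3$ holds outside $Y(f)$. This proves the first item.

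For the second item, the row vector $B_{v,b}M^t$ is an average of $\Delta$ independent vectors of norm at most $\sqrt{K/N}$, each with mean $e_v^\top M^{t+1}$. Its expected distance from this mean is at most $\sqrt{K/(N\Delta)}\le\zeta/(2\sqrt N)$. By McDiarmid's inequality, the distance exceeds $\zeta/\sqrt N$ with probability at most $e^{-\Delta\zeta^2/(8K)}$. So w.h.p., it does so for no block. Now apply Cauchy–Schwarz with the vector $M^{s-t}f$, whose norm is at most $\sqrt N$. ∎

From now on we assume the conclusion of Claim 4.2, and all further arguments are deterministic. We first show that no choice of blocks can steer a walk into a small set.

**Claim 4.3.** Let $|Y_0|\le N/\Gamma$ and $h-t\le s\le h$. Then all selections $S_1,\dots,S_s$ satisfy $S_s\cdots S_1\mathbf 1_{Y_0}\le2h^2\zeta$.

*Proof.* Define
$$Y_{i+1}=\bigcup_{\substack{0\le j\le i\\ i-j<t}}Y\big(M^{i-j}\mathbf 1_{Y_j}\big),\qquad\psi_i=\sum_{j=0}^iM^{i-j}\mathbf 1_{Y_j}.$$
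We show by induction that $S_i\cdots S_1\mathbf 1_{Y_0}\le\psi_i+i^2\zeta$. The case $i=0$ is trivial. At a vertex of $Y_{i+1}$, the bound for $i+1$ holds because $\psi_{i+1}\ge1$ there. At any other vertex, apply Claim 4.2 to each of the $i+1$ terms of $\psi_i$, using the first item if $i-j<t$ and the second otherwise. This gives $S_{i+1}\psi_i\le\psi_{i+1}+(i+1)\zeta$ at that vertex, which completes the induction.

Next, let $\beta_i=K|Y_i|/N$ and $a_i=2^{i/(2t)}$. We show by induction that
$$\beta_i\le Z^{-a_i}.\tag{4}$$
For $i=0$, we have $\beta_0\le K/\Gamma\le1/Z$. For the step, note that a nonempty $Y_j$ has $\beta_j>1/N\ge Z^{-2k}$, so (4) for $j$ implies $a_j<2k\le2t$. Consider such a $j$ with $q=i-j<t$. By Claims 4.2 and 2.2, it contributes to $\beta_{i+1}$ at most
$$\frac{\beta_j^{1+q/t}}\Gamma\le\frac1t\,Z^{-a_j(1+q/t)-1}.$$
Since $2^z\le1+z$ on $[0,1]$,
$$a_{i+1}=a_j2^{(q+1)/(2t)}\le a_j\Big(1+\frac{q+1}{2t}\Big)\le a_j\Big(1+\frac qt\Big)+1.$$
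Empty sets $Y_j$ contribute nothing, and at most $t$ indices contribute. This proves (4).

For $j\ge t'$ we have $a_j\ge2k$, so $Y_j$ is empty. For $j<t'$ we have $s-j\ge2t$, so Claim 2.2 gives $M^{s-j}\mathbf 1_{Y_j}\le\beta_j\le\zeta$. Hence $\psi_s\le t'\zeta$, and $t'+s^2\le2h^2$ finishes the proof. ∎

**Claim 4.4.** For $s\in\{h,h+1\}$, all selections $S_1,\dots,S_s$ and all $T\subseteq V$,
$$|S_s\cdots S_1\mathbf 1_T-M^s\mathbf 1_T|\le3h^3\zeta.$$

*Proof.* The difference telescopes to
$$\sum_{i=1}^sS_s\cdots S_{i+1}(S_i-M)M^{i-1}\mathbf 1_T.$$
By the second item of Claim 4.2, each term with $i>t$ is at most $\zeta$ in absolute value. For $i\le t$, the first item gives $|(S_i-M)M^{i-1}\mathbf 1_T|\le\zeta+\mathbf 1_Y$ for a set $Y$ of size at most $N/\Gamma$. Since $h-t\le s-i\le h$, Claim 4.3 bounds this term by $\zeta+2h^2\zeta$. The total is at most $(h+1)\zeta+2th^2\zeta\le3h^3\zeta$. ∎

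**The Data Structure.** For each *layer* $1\le i\le h+1$ and each vertex $v$, we store a *damage* $\mathbf r_i(v)$ and a pointer $b_i(v)\in\mathbb Z_D$, both initially $0$. We fix $\mathbf r_0=0$. The block $(v,b_i(v))$ is *active* in layer $i$.

In layer $i$, the *cost* of a slot of $v$ is

- $0$ if the slot is empty,
- $1$ if its edge has been deleted, and
- $\mathbf r_{i-1}(w)$ if it holds an undeleted edge $vw$.

The cost of a block is the average cost of its slots. The witness $W$ consists of the undeleted edges in active blocks, so it has the claimed size. The set $P$ consists of the vertices with $\mathbf r_h(v)>0$ or $\mathbf r_{h+1}(v)>0$. After each deletion, we run the following procedure.

> **Algorithm 3: Repair**
>
> For $i=1,\dots,h+1$, and for each vertex $v$ with a slot whose cost in layer $i$ has changed:
> - While the active block of $v$ in layer $i$ costs at least $\mathbf r_i(v)+\zeta$:
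>   - Increment $b_i(v)$ modulo $D$.
>   - If $b_i(v)=0$, increase $\mathbf r_i(v)$ by $\zeta$.

**Invariant 4.5.** After each call to Repair, every block of $v$ costs at least $\mathbf r_i(v)$ in layer $i$, and the active block costs less than $\mathbf r_i(v)+\zeta$. Moreover, $\mathbf r_i\le1$.

*Proof.* We use induction on $i$. As $\mathbf r_{i-1}$ is nondecreasing and at most $1$, costs in layer $i$ are nondecreasing and at most $1$. The value $\mathbf r_i(v)$ rises only after every block of $v$ has been seen to cost at least the new value. This gives the first and last statements. The second is the exit condition of the loop. ∎

**Analysis (Set $P$).** The average cost of the blocks of $v$ equals the average cost of its $D$ slots. By Invariant 4.5, $\mathbf r_i(v)$ is at most this average. A deleted edge occupies two slots, and at most $D$ slots lead to any given vertex. Summing over $v$ gives
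$$\|\mathbf r_i\|_1\le\|\mathbf r_{i-1}\|_1+2d/D,$$
so $\|\mathbf r_i\|_1\le2id/D$. Positive entries are at least $\zeta$, and therefore $|P|\le(4h+2)Zd/D$.

**Analysis (Correctness).** Let $S_i$ be the selection formed by the active blocks of layer $i$. An *$i$-step active walk* from $v$ picks a uniform slot in the active block of $v$ in layer $i$. If the slot is empty, the walk vanishes. Otherwise it crosses the edge, whether deleted or not, and continues with an $(i-1)$-step active walk. It ends in a set $T$ with probability $(S_i\cdots S_1\mathbf 1_T)(v)$.

We claim that the walk crosses a deleted edge with probability at most $\mathbf r_i(v)+i\zeta$. By induction on $i$, this probability is at most the cost of the active block plus $(i-1)\zeta$, and Invariant 4.5 gives the claim.

Now let $xy$ be supported, with $x,y\notin P$. Let $T_x$ be the set of vertices at distance more than $h$ from $x$ in $W$. Let $T_y$ be the set of vertices at distance more than $h+1$ from $y$ in $W$. An $h$-step active walk from $x$ can end in $T_x$ only by crossing a deleted edge, which has probability at most $h\zeta$. By Claim 4.4,
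$$(M^h\mathbf 1_{T_x})(x)\le h\zeta+3h^3\zeta\le4h^3\zeta\le\frac1{25K}.$$
In the same way, $(M^{h+1}\mathbf 1_{T_y})(y)\le1/(25K)$.

Suppose that $\mathrm{dist}_W(x,y)>2h+1$. Then $T_x\cup T_y=V$, and Claim 2.2 yields
$$M^{2h+1}(x,y)=\sum_zM^h(x,z)M^{h+1}(y,z)\le\frac KN\Big((M^h\mathbf 1_{T_x})(x)+(M^{h+1}\mathbf 1_{T_y})(y)\Big)\le\frac2{25N}.$$
This is less than $1/(8N)$, which contradicts that $xy$ is supported.

**Analysis (Run-time).** Each damage value rises at most $Z$ times. Hence each pointer moves at most $(Z+1)D$ times, and each slot changes its cost at most $Z+1$ times per layer. Each such event takes time $O(\Delta)$, including the update of $W$ through reference counts. The total time is $O(hNDZ\Delta)=NDK^{O(1)}$. This proves Lemma 4.1. ∎

## 5 Maintaining the Spanner via Batching

We now combine Lemmas 3.2 and 4.1 to prove Theorem 1.2.

**High-Level Algorithm.** We keep levels $0,1,\dots,I$, where $I=2\ell$. To *build* a level from a set of edges, we apply Lemma 3.2 to these edges and start Lemma 4.1 on every flat piece, using fresh randomness. The spanner $H$ consists of the undeleted edges of all sparse pieces and the edges of all witnesses. We maintain it using reference counts.

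**Initialization.** All levels are empty, and a counter $z$ is set to $0$.

**Update.** An edge that the adversary deletes and later inserts again is treated as a new edge.

> **Algorithm 4: Processing Updates**
>
> **Insert$(e)$**
> 1. Increment $z$, and let $i\le I$ be maximal such that $2^i$ divides $z$.
> 2. Collect $e$ and all undeleted edges owned by pieces of levels $0,\dots,i$.
> 3. Discard these levels, and build level $i$ from the collected edges.
>
> **Delete$(e)$**
> 1. Delete $e$ from every piece that contains it.
> 2. Each flat piece *releases* the undeleted edges that it owns at newly pruned vertices.
> 3. Call Insert on each released edge.

A piece gives up ownership of a released edge, but does not delete it. The edge is still present in $G$ and remains available to the witness. Releasing edges therefore causes no further damage.

**Analysis (Correctness).** After each update, every edge $uv$ of $G$ has an owner. If the owner is sparse, then $uv\in H$. If it is flat, then $uv$ is supported in it and neither end is pruned. Lemma 4.1 then gives a walk of length at most $2h+1$ in the witness, which maps to a walk from $u$ to $v$ in $H$. As $H\subseteq G$, the graph $H$ is a spanner of stretch $2h+1$.

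The input of each build is fixed before its random bits are drawn. Once a build succeeds, its guarantees hold for every later deletion sequence. A union bound over the polynomially many builds therefore proves correctness w.h.p., even if the adversary sees all past random bits.

**Analysis (Size).** By Lemmas 3.2 and 4.1, each level contributes $nK^{O(1)}$ edges to $H$. There are $2\ell+1$ levels, so $|E(H)|\le nK^{O(1)}$.

**Analysis (Run-time).** Level $i$ is built at most once per $2^i$ calls to Insert, and from at most $2^i$ edges. For $i<I$, the latter follows by induction, since level $i$ is empty just before it is built and $1+\sum_{j<i}2^j=2^i$. For $i=I$, it holds because $2^I\ge n^2$.

A build from $m$ edges takes time $mK^{O(1)}$, including all future repairs and the eventual removal of the level. Each call to Insert thus costs amortized time $K^{O(1)}$.

It remains to count these calls. A flat piece that has received $d$ deletions has released at most $D|P|\le(4h+2)Zd$ edges. A deleted edge lies in $K^{O(1)}$ pieces over all levels. Hence each deletion accounts for $K^{O(1)}$ calls to Insert, and these calls cause no deletions. The amortized update time is $K^{O(1)}$.

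**Choosing the Parameter.** We have obtained stretch $O(k\log^2k)$, size $O(nK^{C_0})$ and amortized update time $O(K^{C_0})$ for an absolute integer constant $C_0\ge10$. Given the parameter $k$ of Theorem 1.2, we run the algorithm with parameter $C_0k$. If $c$ is small enough, then $n$ is sufficiently large and (1) holds. The stretch is still $O(k\log^2k)$, and $K^{C_0}=n^{1/k}$. This proves Theorem 1.2. ∎
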